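\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\poly}{\operatorname{poly}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\title{Prescribing the Dehn functions of finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce a method for constructing groups with precisely prescribed Dehn function, based on central extensions of amalgams of direct products. We show that there is a constant $k_0$ such that, for the time function $T(n)\geq n$ of any non-deterministic Turing machine and any integer $k\geq k_0$, the function $T^k$ is equivalent to the Dehn function of a torsion-free finitely presented group. In contrast to the theorem of Sapir, Birget and Rips, no superadditivity is required. Thus Dehn functions and time functions coincide up to taking powers. The same method yields a finitely presented group with continuum many non-homeomorphic asymptotic cones. We also determine the Dehn functions of the coabelian groups studied by Kropholler and Llosa Isenrich.
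\end{abstract}

\maketitle

\section{Introduction}

The Dehn function $\delta_G(n)$ of a finitely presented group $G$ records how many relations are needed to fill a null-homotopic word of length at most $n$. It is a basic problem of geometric group theory to decide which functions arise in this way. Brady and Bridson showed that the exponents of Dehn functions of the form $n^\alpha$ are dense in $[2,\infty)$ \cite{BB}. Sapir, Birget and Rips related the general problem to the time functions of Turing machines \cite{SBR}, and Olshanskii obtained realisation results all the way down to $n^2$ \cite{Ol18}.

The functions realised in these works are \emph{superadditive}: they satisfy $f(m+n)\geq f(m)+f(n)$. This condition enters whenever one cuts a loop into pieces and adds up their areas. For the same reason many upper bounds involve the \emph{superadditive closure} $\overline f$, the least superadditive function above $f$. An example is the bound of Kropholler and Llosa Isenrich for coabelian subgroups of direct products \cite{KLI}. Guba and Sapir proved that $\delta_{G\ast\ZZ}\asymp\overline{\delta_G}$ and conjectured that always $\delta_G\asymp\overline{\delta_G}$ \cite{GS}; see also \cite[Section 4.3.A]{Sa}. In that case there would be no other functions to realise.

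In this work we treat the realisation problem for arbitrary non-decreasing functions. It turns out that above a fixed polynomial every such function is a Dehn function, provided that it can be computed fast enough.

\subsection{Dehn functions and time functions}
Every Dehn function is equivalent to the time function of a non-deterministic Turing machine \cite[Theorem 1.1]{SBR}. Conversely, if $T$ is a time function and $T^4$ is superadditive, then $T^4$ is equivalent to a Dehn function \cite[Theorem 1.3]{SBR}. Our main result is a converse which holds for all machines.

\begin{theorem}\label{thm:main}
There is an integer $k_0$ with the following property. Let $T(n)\geq n$ be the time function of a non-deterministic Turing machine and let $k\geq k_0$ be an integer. Then there is a torsion-free finitely presented group $G$ with $\delta_G(n)\asymp T(n)^k$.
\end{theorem}

This characterises Dehn functions up to powers.

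\begin{corollary}\label{cor:powers}
Let $f(n)\geq n$ be non-decreasing. Some positive integer power of $f$ is equivalent to the Dehn function of a finitely presented group if and only if some positive integer power of $f$ is equivalent to a time function.
\end{corollary}

\begin{corollary}\label{cor:computable}
Let $f\colon\NN\to\NN$ be non-decreasing with $f(n)\geq n^{k_0}$. If the binary expansion of $f(n)$ can be computed in time $O(f(n)^{1/k_0})$, then $f$ is equivalent to the Dehn function of a torsion-free finitely presented group.
\end{corollary}

So one can prescribe where a Dehn function is constant, where it jumps and how high. As a special case, the conjecture of Guba and Sapir fails, even for torsion-free groups with a polynomial isoperimetric inequality (Example \ref{ex:plateau}).

The description of Dehn functions proposed in \cite{SBR} rests on two conjectures. One is superadditivity. The other says that the square root of a time function is equivalent to a time function. By Theorem \ref{thm:main}, the second alone would imply that above a fixed polynomial the Dehn functions are exactly the time functions. We do not decide it here. Our constant $k_0$ is much larger than $4$, and we have not tried to optimise it.

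\subsection{Asymptotic cones of finitely presented groups}
Gromov asked whether the asymptotic cones of a group can depend on the choices in their definition \cite{Gr93}. Among finitely generated groups, Thomas and Velickovic found an example with two non-homeomorphic cones \cite{TV}, and Dru\c{t}u and Sapir one with $2^{\aleph_0}$ \cite{DS}. If the Continuum Hypothesis fails, then certain lattices have $2^{2^{\aleph_0}}$ cones; if it holds, then no finitely generated group has more than $2^{\aleph_0}$ \cite{KSTT}. Without set-theoretic assumptions, Olshanskii and Sapir constructed a finitely presented group with two non-homeomorphic cones \cite{OS}, and Osin and Ould Houcine one with infinitely many \cite{OOH}. To our knowledge the latter was the best result so far. Combining their strategy with our method we obtain:

\begin{theorem}\label{thm:cones}
There is a finitely presented group with $2^{\aleph_0}$ pairwise non-homeomorphic asymptotic cones.
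\end{theorem}

\subsection{Coabelian subgroups of direct products}
For the groups $K$ below, \cite[Theorems 3.2 and 4.2]{KLI} give $f\preccurlyeq\delta_K\preccurlyeq\overline f\cdot\log$, and $\delta_K\asymp f$ if $f(n)/n$ is superadditive. By Corollary \ref{cor:computable} the two bounds can differ by much more than a logarithm. A short argument shows that the lower one is always correct.

\begin{theorem}\label{thm:coabelian}
Let $m\geq1$ and let $\phi_i\colon G_i\to\ZZ^m$, $1\leq i\leq r$, be epimorphisms from finitely presented groups. Assume that $r=3$ and all $\phi_i$ split, or that $r=4$ and $\ZZ^m=A\oplus B$ where all $\phi_i$ have sections over $A$ and over $B$. Let $f$ be the Dehn function of $G_1\times\dots\times G_r$. Then $K=\ker(\sum_i\phi_i)$ satisfies $\delta_K\asymp f$.
\end{theorem}

\subsection*{Notation}
We write $f\preccurlyeq g$ if $f(n)\leq Cg(Cn+C)+Cn+C$ for some $C$, and $f\asymp g$ if also $g\preccurlyeq f$. We put $[x,y]=xyx^{-1}y^{-1}$. Constants in $O(\cdot)$ may depend on all groups, machines and exponents that have been fixed. By $\poly(n)$ we mean a bound $O(n^d)$ whose degree $d$ depends \emph{only} on the degrees of the polynomial bounds that are being assumed.

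\subsection*{Structure}
Section \ref{sec:background} contains background and two embedding results. In Section \ref{sec:central} we amalgamate direct products so that the relations of a given group $Q$ become central, and prove a lower bound for their areas. In Section \ref{sec:timer} we choose $Q$ such that the relation attached to an input accepted in time $\theta$ has area about $\theta^k$, while many such relations can be filled together for the price of one. This proves Theorem \ref{thm:main}. The remaining results are proved in Section \ref{sec:applications}.

\section{Dehn functions, time functions and embeddings}\label{sec:background}

The \emph{area} $\Area_G(w)$ of a word $w$ with respect to a finite presentation of $G$ is the least number of conjugates of relators and their inverses whose product is freely equal to $w$. It is infinite if $w\neq1$ in $G$. The Dehn function $\delta_G(n)$ is the largest area of a null-homotopic word of length $\leq n$. The \emph{cost} of transforming $w$ into $w'$ is $\Area_G(w^{-1}w')$.

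We use van Kampen's Lemma in the following form, for arbitrary sets of relators: if $w$ is a product of $N$ conjugates of relators of length $\leq\ell$, then it is a product of at most $N$ conjugates of these relators by words of length $\leq|w|+N\ell$. In an HNN extension with stable letter $c$, a \emph{pinch} is a subword $c^{\pm1}Uc^{\mp1}$ where $U$ is a word in the base group which lies in the corresponding associated subgroup. We refer to \cite{LS} for Britton's Lemma and normal forms.

Turing machines are non-deterministic and may have several tapes. The \emph{time function} $T(n)$ is the least number such that every accepted input of length $\leq n$ has an accepting computation of length $\leq T(n)$.

\begin{theorem}[{\cite[Theorem 1.1]{BORS}}]\label{thm:BORS}
A finitely generated group whose word problem is accepted in non-deterministic time $O(n^a)$, $a\geq 1$, is an undistorted subgroup of a finitely presented group with Dehn function $\preccurlyeq n^{8a+2}$.
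\end{theorem}

\subsection{Coding infinitely many generators}
Let $S$ be a group with generators $s_\beta$ indexed by distinct non-empty binary strings $\beta$, their \emph{names}. The \emph{size} of a word is the total length of the names of its letters. We need a quantitative form of the Higman--Neumann--Neumann embedding. Let $E=F(b_0,b_1,b_2)$, read $\beta$ as a positive word in $b_0,b_1$, and put $\omega_\beta=\beta b_2\beta b_2\beta^{-1}$. For a set $J$ of names let
\[
S^J=\langle S\ast E,\ c\mid c\,\omega_\beta c^{-1}=\omega_\beta s_\beta\ \ (\beta\in J)\rangle .
\]
We give the four new generators arbitrary new names. For $\beta\in J$ the element $s_\beta$ is represented by its \emph{code word} $\omega_\beta^{-1}c\,\omega_\beta c^{-1}$, of length $6|\beta|+6$.

\begin{lemma}\label{lem:coding}
The group $S^J$ is an HNN extension of $S\ast E$. Let $w$ be a word of size $n$ in $S^J$.
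\begin{enumerate}
\item If $w$ represents an element of $S$, then so does a word of size $O(n)$ in the generators of $S$, with the same value.
\item If $w$ is null-homotopic, then it is a product of $\poly(n)$ conjugates of displayed relators and of null-homotopic words of $S$, all of size $O(n)$.
\item If the set of names, the set $J$ and the word problem of $S$ are accepted in non-deterministic polynomial time, then the word problem of $S^J$ is accepted in non-deterministic time $\poly(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In a reduced product of the $\omega_\beta^{\pm1}$ no letter $b_2$ cancels. Indeed, the word separating the letters $b_2^{\pm1}$ of adjacent factors has the form $\beta^{-1}\gamma$, and if $\beta=\gamma$ then the exponents agree. So the $\omega_\beta$ freely generate a subgroup $A$, and such a product has length at least $\sum|\beta|$. Projecting to $E$ shows that the $\omega_\beta s_\beta$ freely generate a subgroup $A'$. Hence $S^J$ is an HNN extension. Killing $S$ and $c$ retracts it onto $E$. Thus, if a word of size $n'$ represents an element of $A$ or $A'$, then the expression of this element in the free basis, its \emph{standard form}, has size $O(n')$.

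Starting with $w$, repeatedly replace a pinch by the standard form of the element it represents. At each stage the current word arises from $w$ by replacing disjoint subwords by their standard forms, so it has size $O(n)$. If $w$ represents an element of $S$, we reach a word in $S\ast E$ after at most $n$ steps, and deleting its $E$-letters proves (1). Each step uses one null-homotopic word of $S\ast E$ and $O(n)$ displayed relators, all of size $O(n)$. A null-homotopic word of $S\ast E$ can be reduced by successively deleting trivial syllables. This proves (2). For (3), guess a factorisation as in (2) with conjugators of polynomial size, and verify it.
\end{proof}

\begin{lemma}\label{lem:values}
Let $D$ be a group with a central subgroup $C$ and let $g_\beta\in D$ for $\beta\in J$. There are a group $D^+\geq D$ in which $C$ is central and a homomorphism $E\ast\langle c\rangle\to D^+$ sending the code word of each $s_\beta$ to $g_\beta$.
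\end{lemma}
\begin{proof}
In $D\ast_C(C\times E)$ both $\{\omega_\beta\}$ and $\{\omega_\beta g_\beta\}$ freely generate subgroups meeting $C$ trivially, as one sees by projecting to $E$. Let $D^+$ be the HNN extension in which $c$ centralises $C$ and conjugates each $\omega_\beta$ to $\omega_\beta g_\beta$.
\end{proof}

\subsection{Avoiding torsion}
Mihailova's fibre product and Higman's rope trick (see \cite[Chapter IV]{LS}) give a torsion-free version of Theorem \ref{thm:BORS}.

\begin{proposition}\label{prop:torsionfree}
Let $B$ be a finitely generated torsion-free group whose word problem is accepted in non-deterministic polynomial time. Then $B$ is an undistorted subgroup of a torsion-free finitely presented group $H$ with $\delta_H(n)\leq\poly(n)$.
\end{proposition}
\begin{proof}
Let $B=\langle X\rangle\leq H_0=\langle Y\rangle$ be as in Theorem \ref{thm:BORS}, with $X\subset Y$. Let $M\leq\Phi=F(Y)\times F(Y)$ consist of the pairs whose entries agree in $H_0$. It is generated by the $(y,y)$ and the $(r,1)$ with $r$ a defining relator, and it is polynomially distorted by van Kampen's Lemma. The group $K=\langle\Phi,\tau\mid[\tau,M]\rangle$ is finitely presented and torsion-free. Deleting the two stable letters of a pinch shortens a word at polynomial cost. So $\delta_K(n)\leq\poly(n)$, and geodesic words contain no pinches.

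Let $\psi\colon K\to(H_0\times H_0)\rtimes\ZZ/2$ be the natural map sending $\tau$ to the involution $\iota$ which swaps the factors. Put $F=F(X)\times1$ and $L=\langle F,\tau F\tau^{-1}\rangle$. The first coordinate of $\psi$ is a homomorphism $\varphi\colon L\to B$, and $|\varphi(l)|_B=O(|l|_K)$ since $B$ is undistorted in $H_0$.

We claim that $L$ is polynomially distorted in $K$. Let $l\in L$ have $|l|_K=n$, and write $l=f_0\tau f_1\tau^{-1}f_2\cdots\tau^{-1}f_j$ with $f_i\in F$ and $j$ minimal. This word has no pinches. By Britton's Lemma $j\leq n$, and the prefix ending in $f_i$ lies in $g_iM$ for a prefix $g_i$ of a geodesic word for $l$. Its image $(a_i,b_i)\iota^i$ under $\psi$ therefore satisfies $|a_ib_i^{-1}|_{H_0}\leq n$. Passing from $i-1$ to $i$ multiplies one entry by $f_i$ and fixes the other. By induction $|a_i|_{H_0},|b_i|_{H_0}\leq(i+1)n$, so the image of $f_i$ in $B$ has length $O(n^2)$. Elements of $\ker(F\to B)$ commute with $\tau$. Moving them to the right, we may assume $|f_i|=O(n^2)$ for $i<j$. The retraction $K\to\Phi$ then gives $|f_j|=O(n^3)$, proving the claim.

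Let $H$ be the HNN extension of $K\times B$ with $s(l,1)s^{-1}=(l,\varphi(l))$ for $l\in L$. It is torsion-free. Write $\bar x$ for the generator of the factor $B$ corresponding to $x\in X\subset F$. Consider the finite set of relations consisting of those of $K$, the commutators of the $\bar x$ with the generators of $K$, and $sxs^{-1}=x\bar x$, $[s,\tau x\tau^{-1}]=1$. If $r$ is null-homotopic in $B$, they yield at polynomial cost
\[
r\bar r=srs^{-1}=s\tau r\tau^{-1}s^{-1}=\tau r\tau^{-1}=r .
\]
So null-homotopic words of $K\times B$ have polynomial area. Killing $B$ and $s$ retracts $H$ onto $K$. Hence a word of length $n'$ representing $(l,1)$ or $(l,\varphi(l))$ has the same value as a word of length $O(n')$ in $K\times B$. As in Lemma \ref{lem:coding}, we can therefore remove all pinches from a word of length $n$ while keeping its length $O(n)$. By the claim each step has polynomial cost. Thus our relations present $H$, we have $\delta_H(n)\leq\poly(n)$, and $B$ is undistorted.
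\end{proof}

\section{Central amalgam method}\label{sec:central}

Throughout this section $Q=F/R$ with $F=F(X)$ is a subgroup of a finitely presented group $H$ with generating set $Y\supset X$. We assume that the elements of $X$ are distinct and non-trivial in $Q$, and that $Q$ is undistorted, say $|q|_X\leq\lambda|q|_Y$ for $q\in Q$.

\begin{definition}
The group $G=G(Q,H)$ is generated by three copies $X_1,X_2,X_3$ of $X$ and two copies $Y^{(1)},Y^{(2)}$ of $Y$. The copies of a word $w$ are written $w_i$ and $w^{(i)}$. The relations are, for $x,x'\in X$ and $y\in Y$:
\begin{itemize}
\item[(G1)] $[x_i,x'_j]=1$ for $i\neq j$;
\item[(G2)] the defining relations of $H$ in $Y^{(1)}$ and in $Y^{(2)}$;
\item[(G3)] $[x_i,y^{(i)}]=1$ for $i=1,2$;
\item[(G4)] $x^{(1)}=x_2x_3$ and $x^{(2)}=x_1x_3$.
\end{itemize}
\end{definition}

This finite presentation makes every relation of $Q$ central. The closest earlier constructions that we know are the centre-preserving Higman embeddings of \cite{OH,OOH}.

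\begin{lemma}\label{lem:central}
Let $r\in R$. Then $r_1=r_2=r_3^{-1}$ in $G$, and these words commute with every generator. Each of these identities has cost $O(|r|^2+\Area_H(r))$.
\end{lemma}
\begin{proof}
By (G2) we have $r^{(1)}=r^{(2)}=1$. Applying (G4) and sorting the letters by (G1) gives $r_2r_3=r_1r_3=1$. The letters of $r_1$ commute with $X_2\cup X_3\cup Y^{(1)}$, and those of $r_2$ commute with $X_1\cup Y^{(2)}$.
\end{proof}

\begin{remark}\label{rem:collect}
Suppose that $\delta_H$ is polynomially bounded. Take a product of at most $n$ conjugates of words $r_i^{\pm1}$, where all $r\in R$ and all conjugators have length $\leq n$. By Lemma \ref{lem:central} we can, at cost $\poly(n)$, remove the conjugators, rewrite all factors in $X_1$ and put them in any order. We call this \emph{collecting}.
\end{remark}

Let $Z=\{r_1\mid r\in R\}$ and $\bar G=G/Z$. The presentation exhibits $\bar G$ as an amalgam
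\[
\bar G=P_1\ast_{E_1}P_0\ast_{E_2}P_2,\qquad P_0=\langle X_1,X_2,X_3\rangle\cong Q^3,\qquad P_i=\langle Y^{(i)},X_i\rangle\cong H\times Q,
\]
with $E_i=\langle X^{(i)},X_i\rangle\cong Q\times Q$. Define $(p_1,p_2,p_3)\colon\bar G\to H^3$ as the inclusion on $P_0=Q^3$ and by $y^{(1)}\mapsto(1,y,y)$, $y^{(2)}\mapsto(y,1,y)$. This homomorphism is injective on each vertex group, and each $p_i$ is $1$-Lipschitz.

\subsection{Tessellating a loop by triangles}
For $g\in\bar G$ let $I_g$ be the segment of the Bass--Serre tree with vertices $gP_1,gP_0,gP_2$. A finite subset of $\bar G$ lies in a left coset of a vertex group if and only if the corresponding segments have a common point.

\begin{lemma}\label{lem:tessellate}
A word $w$ of length $n$ which is null-homotopic in $\bar G$ is freely equal to a product of conjugates of defining relators of $G$ and of words $r_i$ with $r\in R$ and $|r|=O(n)$. If $\delta_H$ is polynomially bounded, then $\poly(n)$ factors suffice.
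\end{lemma}
\begin{proof}
We may assume $n\geq3$. Let $I_0,\dots,I_{n-1}$ be the segments of the vertices of the loop $w$. Cyclically consecutive ones meet. If $n\geq4$, then two non-consecutive ones meet. Indeed, if $I_0\cap I_2=\emptyset$, then an edge separating them lies in $I_1$ and in the connected set $I_3\cup\dots\cup I_{n-1}$. Moreover, three pairwise intersecting subtrees have a common point. By induction we can divide the loop into $n-2$ triangles, each with its vertices in a coset of some $P_i$.

An \emph{$i$-word} is a word in the generators of $P_i$ displayed above. Using the $p_j$ and that $Q$ is undistorted, we see that an element of $P_i$ of length $\leq n$ in $\bar G$ is represented by an $i$-word of length $O(n)$. Label the sides of each triangle by such words. By (G1) or (G3), a null-homotopic $i$-word can be sorted at quadratic cost into at most three words $r_j$ and at most one null-homotopic word of $H$. This fills the triangles.

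It remains to fill the bigons between two labels of the same side, where the letters of $w$ also count as labels. Such a bigon consists of an $i$-word and a $j$-word, and we have just treated the case $i=j$. If $i\neq j$ and $j\neq0$, then their common value lies in $E_j$. It is thus represented by a word of length $O(n)$ in $X^{(j)}\cup X_j$, which (G4) turns into a $0$-word. This reduces us to the case $i=j$.
\end{proof}

\subsection{A lower bound on area}
A homomorphism on a normal subgroup of $F$ is \emph{invariant} if it is constant on $F$-conjugacy classes. The next result says that a relation of $Q$ has large area in $G$ if its class in $R/[F,R]$ vanishes only because of very long relations. It is a form of Gromov's filling radius inequality \cite{Gr83}. The minimal loop argument in its proof follows Alon, Seymour and Thomas \cite{AST}.

\begin{proposition}\label{prop:lower}
There is $\epsilon>0$ with the following property. Let $s\geq1/\epsilon$, let $R'\leq R$ be a normal subgroup of $F$ containing all elements of $R$ of length $\leq s$, and let $\chi$ be an invariant homomorphism from $R'$ to an abelian group. If $r\in R$ satisfies $|r|\leq\epsilon s$ and $\chi(r)\neq0$, then $\Area_G(r_1)\geq\epsilon s^2$.
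\end{proposition}
\begin{proof}
Let $\mu$ be the maximal length of a defining relator of $G$ and let $\ell=\lfloor s/(3\lambda)\rfloor$. For small $\epsilon$ we have $\ell\geq2\mu$ and $|r|\leq\ell$. Call a subset of $\bar G$ or $H$ \emph{small} if it has diameter $\leq\ell$.

\emph{Step 1: a local cocycle.} For a finite set $\Sigma\subset\bar G$ let $\mathcal K(\Sigma)$ be the nerve of the family $(I_g)_{g\in\Sigma}$. By the Nerve Theorem it is homotopy equivalent to a forest, so its first and second homology vanish. We work with its integral ordered chain complex, in which vertices may be repeated.

Choose a geodesic word $\sigma(q)\in F$ for each $q\in Q$, with $\sigma(x)=x$ for $x\in X$. For a small triple in $H$ which lies in a left coset of $Q$, put $\sigma_{ij}=\sigma(h_i^{-1}h_j)$ and
\[
\theta(h_0,h_1,h_2)=\chi(\sigma_{01}\sigma_{12}\sigma_{02}^{-1}).
\]
This is defined since $3\lambda\ell\leq s$. Put $\theta=0$ on all other small triples. Then $\theta$ is invariant under left translation by $H$. It satisfies the cocycle identity on small quadruples in a coset of $Q$, because
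\[
(\sigma_{01}\sigma_{12}\sigma_{02}^{-1})(\sigma_{02}\sigma_{23}\sigma_{03}^{-1})=\sigma_{01}(\sigma_{12}\sigma_{23}\sigma_{13}^{-1})\sigma_{01}^{-1}\cdot(\sigma_{01}\sigma_{13}\sigma_{03}^{-1}).
\]
Let $\Theta=\theta p_1+\theta p_2-\theta p_3$. Each $p_j$ maps a coset of $P_0$ into a coset of $Q$. On a coset of $P_i$ with $i\neq0$ two terms cancel by left invariance, leaving $\theta p_i$, and $p_i$ maps this coset into a coset of $Q$. Hence $\Theta$ is a $2$-cocycle on $\mathcal K(\Sigma)$ for every small $\Sigma$.

For a $1$-cycle $\gamma$ in such a complex put $\kappa(\gamma)=\Theta(b)$, where $\partial b=\gamma$. This is independent of $b$. It is independent of $\Sigma$, since $b$ can be chosen on the vertices of $\gamma$. So $\kappa$ is translation invariant, and additive on cycles supported in a common small set. A word $w$ of length $\leq\ell$ which is null-homotopic in $\bar G$ defines the cycle $\sum\pm(g,gx)$ of its edges, and hence a value $\kappa(w)$.

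\emph{Step 2: values of $\kappa$.} If all vertices of $w$ lie in one $P_i$, we can take $b=\sum\pm(1,g,gx)$. Suppose also that $p_j$ sends each generator occurring in $w$ into $X\cup\{1\}$, so that $p_j(w)$ is a word in $X$. Then the words $\sigma(p_jg)\,p_j(x)\,\sigma(p_j(gx))^{-1}$ telescope, and $\theta p_j(b)=\chi(p_j(w))$. Therefore $\kappa(r_1)=\chi(r)\neq0$. Also, $\kappa$ vanishes on the defining relators of $G$. For (G1) and (G4) the vertices lie in $P_0$ and all $p_j(w)$ are freely trivial. For (G2) and (G3) they lie in $P_i$, where $\Theta=\theta p_i$, and $p_i(w)$ is freely trivial.

\emph{Step 3: a minimal loop.} We may assume $r_1=1$ in $G$. Among the null-homotopic words $w$ of $G$ with $|w|\leq\ell$ and $\kappa(w)\neq0$, choose one of least area and, subject to this, of least length. Let $D$ be a van Kampen diagram of least area for $w$. It has a face, as $w$ is not freely trivial. If its boundary path visited a vertex twice, it would split into two shorter loops of no greater area, one of them with $\kappa\neq0$. So $D$ is a disc.

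Pushing a boundary edge across the adjacent face lowers the area, preserves $\kappa$ and adds less than $\mu$ to the length. By minimality $|w|>\ell-\mu\geq\ell/2$. Moreover, $\partial D$ is isometrically embedded in the $1$-skeleton of $D$. Otherwise a chord would cut $D$ into two discs of smaller area and perimeter, and $\kappa$ would be non-zero on one of their boundaries.

Let $d_1,d_2$ be the distance functions on the $1$-skeleton from two points of $\partial D$ at distance $|w|/4$. Integrating over the four quarters of the boundary gives $|\oint_{\partial D}d_1\,\mathrm{d}d_2|=|w|^2/8$. This integral is the sum of the integrals around the faces, each of which has absolute value at most $\mu^2$. Hence $\Area_G(r_1)\geq\Area_G(w)\geq\ell^2/(32\mu^2)$.
\end{proof}

Taking for $\chi$ the quotient map $R\to R/[F,R]$ and letting $s\to\infty$, we obtain:

\begin{corollary}\label{cor:centre}
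The map $r\mapsto r_1$ induces an isomorphism $R/[F,R]\cong Z$.
\end{corollary}

\section{Timer method}\label{sec:timer}

Fix a Turing machine with time function $T(n)\geq n$ and an integer $k\geq4$. In this section the degrees of all bounds $\poly(\cdot)$ are independent of the machine and of $k$. Put $L_0=0$ and $L_m=2^{\lfloor km/2\rfloor}$ for $m\geq1$. Then $L_{m+1}\geq2L_m$, and $L_m\geq4^m$ for $m\geq1$. A pair $(u,m)$ is \emph{valid} if $m\geq1$ and $u$ is an input of length $\leq2^m$ with an accepting computation of length $\leq2^m$. For an accepted input $u$ let $m(u)$ be the least such $m$.

\subsection{The group $Q$}
Let $u$ range over all inputs and $(u,m)$ over all valid pairs, and put
\[
\Lambda=\langle v\rangle\times\langle y_u,\ e_{u,m},\ e'_{u,m}\mid[e_{u,m},e'_{u,m}]=y_u\rangle .
\]
The second factor is a free product of groups $\Lambda_u$. Here $\Lambda_u$ is the amalgam of the free groups $F(e_{u,m},e'_{u,m})$ along $\langle y_u\rangle\cong\ZZ$, or just $\langle y_u\rangle$ if $u$ is not accepted. We generate $S=\Lambda\ast\langle t\rangle$ by $t$, the $y_u$, and
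\[
v_m=t^{L_m}vt^{-L_m}\quad(m\geq0),\qquad a_{u,m}=t^{L_m}e_{u,m}t^{-L_m},\qquad a'_{u,m}=t^{L_m}e'_{u,m}t^{-L_m}.
\]
The displayed generators have \emph{level} $m$, and $y_u$ has level $0$. The name of a generator records its type and indices in a standard encoding. For $y_u$ it has length comparable to $|u|+1$. For the displayed generators we pad it to length comparable to $2^m$. Guessing a computation then verifies a name in polynomial time. The \emph{basic relators} are the following words, where $m\geq1$:
\begin{gather*}
z_u=[y_u,v_0],\qquad[a_{u,m},v_m],\qquad[a'_{u,m},v_m],\\
\rho_m=t^{L_m}v_0t^{-L_m}v_m^{-1},\qquad\rho_{u,m}=t^{L_m}y_ut^{-L_m}[a_{u,m},a'_{u,m}]^{-1}.
\end{gather*}
If $u$ is accepted, then $y_u$ is a commutator in the centraliser of $v_0$, and this will kill $z_u$ in $G$. However, the commutator only becomes visible at the scale $L_{m(u)}$.

\begin{lemma}\label{lem:basic}
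A null-homotopic word of size $n$ in $S$ is a product of $\poly(n)$ conjugates of basic relators of size $O(n)$.
\end{lemma}
\begin{proof}
First consider a null-homotopic word of length $\leq n$ in the generators of $\Lambda$. After removing the letters $v$ by commutators, it suffices to treat a word in a single $\Lambda_u$. If it involves only $y_u$, it is freely trivial. Otherwise replace each $y_u$ by a commutator $[e_{u,m},e'_{u,m}]$ with an index $m$ that occurs. While there is more than one syllable, some syllable is freely equal to a power of its commutator. Rewrite it as the same power of the commutator of an adjacent syllable. This lowers the number of syllables and does not increase the length. So $\poly(n)$ relations suffice, and they involve only indices which occur in the word.

Now let $w$ be as in the statement. It is freely equal to a product of at most $n$ terms $t^px^{\pm1}t^{-p}$ with $x\neq t$ a generator and $|p|\leq n/2$. The normal closure of $\Lambda$ is the free product of the groups $t^j\Lambda t^{-j}$, and a term of level $m$ lies in the factor with $j=p+L_m$. Some block of consecutive terms from a single factor has trivial product. By induction it suffices to fill such a block. Any two levels in it satisfy $|L_m-L_{m'}|\leq n$. So either all of them satisfy $L_m\leq2n$, or they are all equal to one $m\geq1$.

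In the second case the block is conjugate to a word in $v_m$ and the $a_{u,m},a'_{u,m}$ for this $m$. These generate the product of $\langle v_m\rangle$ with the free group on the other letters, so the commutator relators suffice. In the first case read $v$, $e_{u,m}$, $e'_{u,m}$ as abbreviations for $v_0$, $t^{-L_m}a_{u,m}t^{L_m}$, $t^{-L_m}a'_{u,m}t^{L_m}$. After applying $\rho_m$ to each $v_m$ with $m\geq1$, the block is conjugate to a word of length $\leq n$ in the generators of $\Lambda$. Each relation of $\Lambda$ needed for it is a product of at most three conjugates of basic relators of size $O(n)$.
\end{proof}

Let $Q=S^J$, where $J$ consists of all names except that of $t$. It is generated by $X=\{t,b_0,b_1,b_2,c\}$; write $Q=F/R$ with $F=F(X)$. From now on we identify the other generators of $S$ with their code words. This makes the HNN relators freely trivial, so Lemmas \ref{lem:coding}(2) and \ref{lem:basic} give:

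\begin{corollary}\label{cor:basic}
An element of $R$ of length $n$ is a product of $\poly(n)$ conjugates of basic relators of length $O(n)$.
\end{corollary}

Let $R_u$ be the normal closure in $F$ of all basic relators except the $\rho_{u,m}$ with this input $u$.

\begin{lemma}\label{lem:characters}
For every input $u$ there is an invariant homomorphism $R_u\to\ZZ$ which is non-zero on $z_u$. For every basic relator $r$, other than the $z_u$ with $u$ accepted, there is an invariant homomorphism $R\to\ZZ$ which is non-zero on $r$ and zero on all other basic relators.
\end{lemma}
\begin{proof}
Let $D=\langle g,h\rangle$ be the integral Heisenberg group and $\zeta=[g,h]$. By Lemma \ref{lem:values} there are homomorphisms from $F$ to groups in which $\zeta$ is central, which kill $t$ and take any prescribed values in $D$ on the code words. We prescribe the following values, and send all code words that are not listed to $1$.
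\begin{itemize}
\item For $z_u$: $y_u\mapsto g$ and $v_j\mapsto h$ for all $j\geq0$.
\item For $[a_{u,m},v_m]$: $a_{u,m}\mapsto g$ and $v_j\mapsto h$ for all $j\geq0$; likewise for $a'_{u,m}$.
\item For $\rho_m$: $v_m\mapsto\zeta$.
\item For $\rho_{u,m}$: $a_{u,m}\mapsto g$ and $a'_{u,m}\mapsto h$.
\end{itemize}
The relator in question maps to $\zeta^{\pm1}$. All other basic relators map to $1$, except for the $\rho_{u,m}$ in the first case. There are no such relators if $u$ is not accepted.
\end{proof}

\subsection{Embedding $Q$}
For $m\geq1$, an \emph{$m$-letter} is either $v_0$ or a $y_u$ with $(u,m)$ valid. If $W$ is a word in $m$-letters, let $W'$ result from it by the substitution $v_0\mapsto v_m$, $y_u\mapsto[a_{u,m},a'_{u,m}]$. Then $t^{L_m}Wt^{-L_m}=W'$ in $Q$. If $W$ has $j$ letters, then $W$ and $W'$ have length $O(j2^m)$ as words in $X$.

\begin{proposition}\label{prop:embedding}
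The group $Q$ is an undistorted subgroup of a torsion-free finitely presented group $H$ with $\delta_H(n)\leq\poly(n)$, such that for all $m\geq1$ and all words $W$ of $j\geq1$ $m$-letters
\[
\Area_H\big(t^{L_m}Wt^{-L_m}(W')^{-1}\big)\leq O(L_m^2)+\poly(j2^m).
\]
\end{proposition}
\begin{proof}
Write the elements of $\ZZ^3=\langle t\rangle\times\ZZ^2$ as $\pi=(h,\pi^\perp)$. For $m\geq1$ and $L=L_m$ let $\Pi_m$ be the path from $0$ to $t^L$ which runs successively through the points
\[
(0,i,0),\qquad(i,L,i),\qquad(L,L-i,L-i),\qquad 0\leq i\leq L.
\]
We generate $\Lambda\ast\ZZ^3$ by the generators of $S$, a basis of $\ZZ^2$, and \emph{auxiliary generators} $x[\pi]=\pi x\pi^{-1}$, one for each $m$, each $m$-letter $x$ and each $\pi\in\Pi_m$. The name of $x[\pi]$ records $m$, $x$ and $\pi$ in binary, and is padded to length comparable to $2^m$.

The word problem for these generators is accepted in time $\poly(n)$. Indeed, we verify the names, write each letter in terms of generators of $\Lambda$ and elements of $\ZZ^3$ in binary, and compute the free product normal form. Triviality in $\Lambda$ is tested as in Lemma \ref{lem:basic}. Put
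\[
P=(\Lambda\ast\ZZ^3)^J=Q\ast_{\langle t\rangle}\ZZ^3,\qquad B=P^{J'},
\]
where $J'$ is the set of auxiliary names and four new code letters are used for $B$. Then $B$ is finitely generated and torsion-free. By Lemma \ref{lem:coding}(3), applied twice, its word problem is accepted in time $\poly(n)$. Let $H\geq B$ be given by Proposition \ref{prop:torsionfree}. We include the generators of $\ZZ^3$ and all code letters among its generators.

\emph{Area.} At cost $O(L^2)$ we replace $t^L$ by a product of $3L$ words of length $\leq2$, representing the steps of $\Pi_m$ from right to left. Let $W[\pi]$ arise from $W$ by replacing each letter $x$ by the code word of $x[\pi]$. Conjugation by one step takes $W[\pi]$ to the corresponding word for the next point. Also $W=W[0]$ and $W[t^L]=W'$. These $3L+2$ identities have length $O(j2^m)$. Their total cost is at most $L\cdot\poly(j2^m)\leq L^2+\poly(j2^m)$.

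\emph{Distortion.} By Lemma \ref{lem:coding}(1) it suffices to show that $|q|_X=O(n)$ whenever $q\in Q$ is represented by a word $w$ of size $n$ in $X$, the basis of $\ZZ^2$ and the auxiliary generators. The group $P$ is the semidirect product of $\ZZ^2$ with the amalgam of the groups $\xi Q\xi^{-1}$, $\xi\in\ZZ^2$, along $\langle t\rangle$. This amalgam retracts onto $Q$: map each factor with $\xi\neq0$ onto $\langle t\rangle$ by the exponent sum of $t$.

Conjugate each letter of $w$ outside $\ZZ^2$ by the image $\xi\in\ZZ^2$ of the preceding prefix. The product of these conjugates is $q$, and we apply the retraction to it. All letters $t^{\pm1}$ survive. Another letter from $X$ survives only if $\xi=0$, and we then assign to it the point $\pi=0$. A letter $x[\pi]$ with $\pi=(h,\pi^\perp)\in\Pi_m$ survives only if $\xi=-\pi^\perp$. It then becomes
\begin{equation}\label{eq:two}
t^hxt^{-h}=t^{h-L_m}x't^{-(h-L_m)},
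\end{equation}
where $x$ and $x'$ have length $O(2^m)$. Let $\pi_1,\pi_2,\dots$ be the points of the surviving letters other than $t^{\pm1}$, and let $\pi_0=0$. Then $\sum_i\|\pi_i^\perp-\pi_{i-1}^\perp\|_1\leq n$.

For each surviving auxiliary letter we will choose one side of \eqref{eq:two}. Let $\eta_i\in\{h,h-L_m\}$ be the resulting exponent. Put $\eta_i=0$ for the other letters and beyond both ends of the sequence. Then $|q|_X\leq O(n)+\sum_i|\eta_i-\eta_{i-1}|$.

Call the points $(h,L_m,h)$ with $0<h<L_m$ \emph{$m$-slanted}. At all points which are not slanted we can choose $\eta_i=0$. On a maximal run of consecutive $m$-slanted points we use the same side of \eqref{eq:two} throughout, such that $|\eta_i|=\min(h,L_m-h)$ at its first point $\pi_i$. The point $\pi_{i-1}^\perp$ lies on the horizontal axis, on the diagonal, or on a vertical line with abscissa $L_{m'}\neq L_m$. Its distance from $\pi_i^\perp=(L_m,h)$ is accordingly at least $h$, $L_m-h$ or $L_m/2$, hence at least $|\eta_i|$. Within the run, $\eta$ changes by exactly as much as $\pi^\perp$. The last value of $|\eta|$ is at most the first plus this variation. Summing over the runs gives $\sum_i|\eta_i-\eta_{i-1}|\leq2n$.
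\end{proof}

\subsection{Computing the Dehn function}
Let $G=G(Q,H)$ with $H$ as in Proposition \ref{prop:embedding}. The point of the next lemma is that its leading term does not depend on $j$.

\begin{lemma}\label{lem:batch}
Let $W$ be a word of $j\geq1$ $m$-letters of the form $y_u$. Then
\[
\Area_G([W,v_0]_1)\leq O(L_m^2)+\poly(j2^m).
\]
\end{lemma}
\begin{proof}
Put $L=L_m$, $N=j2^m$, $\rho=\rho_m$ and $\alpha=t^LWt^{-L}(W')^{-1}$. The word $[W,v_0]$ lies in $R$ and has length $O(N)$. By Lemma \ref{lem:central}, conjugating $[W,v_0]_1$ by $t_1^L$ costs $L\cdot\poly(N)\leq L^2+\poly(N)$. The result is freely equal to $[\alpha W',\rho v_m]_1$.

Replace the two occurrences of $\alpha_1$ by $\alpha_2$, and the two occurrences of the copy of $\rho$ in $X_1$ by the inverse of its copy in $X_3$. By Lemma \ref{lem:central} and Proposition \ref{prop:embedding} this costs $O(L^2)+\poly(N)$. Using (G1), the letters from $X_2\cup X_3$ now cancel at cost $O((L+N)^2)$, and $[W',v_m]_1$ remains.

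The word $[W',v_m]$ is a product of $4j$ conjugates of the relators $[a_{u,m},v_m]^{\pm1}$ and $[a'_{u,m},v_m]^{\pm1}$, one for each letter of $W'$, with conjugators of length $O(N)$. Since $W'$ is a product of commutators, each relator has total exponent zero. Collecting gives the empty word at cost $\poly(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:batch} we have $(z_u)_1=1$ in $G$ if $u$ is accepted. By Corollary \ref{cor:centre} and Lemma \ref{lem:characters}, the remaining basic relators form a basis of the free abelian group $Z$. Since $\bar G$ is an amalgam of torsion-free groups, $G$ is torsion-free.

For the upper bound let $w$ be null-homotopic in $G$ and of length $n$. Apply Lemma \ref{lem:tessellate}, Corollary \ref{cor:basic} and van Kampen's Lemma, and collect. At cost $\poly(n)$ this transforms $w$ into a product $\prod_r r_1^{\nu_r}$ over basic relators $r$ of length $O(n)$, with $\sum|\nu_r|\leq\poly(n)$. As this product is trivial in $Z$, only relators $z_u$ with $u$ accepted have $\nu_r\neq0$. They satisfy $|u|\leq Cn$ for a constant $C\geq1$, so $2^{m(u)}\leq2T(Cn)$.

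Let $W_m$ be the product of the $y_u^{\nu_{z_u}}$ with $m(u)=m$. Collecting in reverse, we pass to $\prod_m[W_m,v_0]_1$ at cost $\poly(n)$. At most $\poly(n)$ of the $W_m$ are non-empty, and we apply Lemma \ref{lem:batch} to each of them. Since $n\leq T(Cn)$, we obtain
\[
\Area_G(w)\leq\sum_{2^m\leq2T(Cn)}O(2^{km})+\poly(T(Cn))=O\big(T(Cn)^k\big)+O\big(T(Cn)^d\big),
\]
where the integer $d$ depends neither on the machine nor on $k$. Put $k_0=\max(4,d)$. Then $\delta_G\preccurlyeq T^k$ for $k\geq k_0$.

For the lower bound choose an input $u$ with $|u|\leq n$ whose shortest accepting computation has length $T(n)$. Then $m=m(u)$ satisfies $2^m\geq T(n)\geq n$. Every relator $\rho_{u,m'}$ has length at least $2L_m$. By Corollary \ref{cor:basic} there is a constant $C'$ such that $R_u$ contains all elements of $R$ of length at most $s=L_m/C'$. Since $|z_u|=O(n)$ and $L_m\geq n^2$, Lemma \ref{lem:characters} and Proposition \ref{prop:lower} apply for large $n$. They give
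\[
\Area_G((z_u)_1)\geq\epsilon s^2\geq\frac{\epsilon}{2C'^2}\,T(n)^k .
\]
As $(z_u)_1$ is null-homotopic of length $O(n)$, we conclude that $T^k\preccurlyeq\delta_G$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Groups with prescribed Dehn function}

\begin{proof}[Proof of Corollary \ref{cor:powers}]
One implication is \cite[Theorem 1.1]{SBR}. Conversely, let $f^j\asymp T$ for a time function $T$. We may assume $T(n)\geq n$, by letting the machine also read and accept all powers of a new input letter. For functions $\geq n$, taking powers preserves $\asymp$. So $f^{jk_0}\asymp T^{k_0}$, and Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:computable}]
As in \cite{SBR}, consider the machine which, on an input of length $n$, computes $f(n)$ and then $\lceil f(n)^{1/k_0}\rceil$ in binary, counts this number down to zero and accepts. Its time function is at least $f(n)^{1/k_0}\geq n$ and is $O(f(n)^{1/k_0})$. Apply Theorem \ref{thm:main} with $k=k_0$.
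\end{proof}

\begin{example}\label{ex:plateau}
Let $n_i=2^{2^i}$, and let $f(n)=n_i^{k_0}$ for the least $i$ with $n_i>n$. Then $n^{k_0}\leq f(n)\leq n^{2k_0}$ for $n\geq2$, and Corollary \ref{cor:computable} provides a torsion-free group $G$ with $\delta_G\asymp f$. Suppose that $g\asymp f$ is superadditive. Then $g(Cn_i)\geq f(n_i)/C$ for some integer $C$ and all large $i$. Hence $g(Cjn_i)\geq jf(n_i)/C$ for $j=\sqrt{n_i}$. But $f$ is constant on $[n_i,n_i^2)$, so $g(Cjn_i)=O(f(n_i))$, a contradiction. In particular, by \cite{GS}, the groups $G$ and $G\ast\ZZ$ have inequivalent Dehn functions.
\end{example}

\subsection{Continuum many asymptotic cones}
As in \cite{OOH}, we use a central extension of a group whose cones have cut points, and recognise the fibres as separating sets. The embedding used there distorts lengths quadratically. Lemma \ref{lem:tessellate} gives linear control, which lets us place infinitely many central elements in a single cone.

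\begin{proof}[Proof of Theorem \ref{thm:cones}]
\emph{Step 1: the group.} Let $\Gamma$ be a finitely presented group with solvable word problem and an element of every prime order, for instance Thompson's group $V$. For each prime $p$ we can effectively find a word $a_p$ of order $p$. Let $\mathcal P_1,\mathcal P_2,\dots$ be an effective list of all non-empty finite sets of primes. Choose a computable sequence $D_0=1,D_1,\dots$ such that for $p\in\mathcal P_i$ the number $d_{i,p}=D_i/p^3$ is an integer which is at least $\max(|a_p|,iD_{i-1})$. The $d_{i,p}$ are distinct, so the elements $c_{i,p}=t^{d_{i,p}}a_pt^{-d_{i,p}}$ generate a free product $C\leq\Gamma\ast\langle t\rangle$ of cyclic groups. Let
\[
Q=F/R=\langle\Gamma\ast\langle t\rangle,\ b\mid[b,c_{i,p}]\ \ (i\geq1,\ p\in\mathcal P_i)\rangle .
\]
An element of $C$ of length $\leq n$ in $\Gamma\ast\langle t\rangle$ involves only factors with $d_{i,p}\leq n$. By Britton's Lemma, an element of $R$ of length $\leq n$ is therefore a consequence of the relators of $\Gamma$ and the $[b,c_{i,p}]$ with $d_{i,p}\leq n$.

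Being recursively presented, $Q$ is an undistorted subgroup of a finitely presented group $H_0$ \cite{Ol97}. Put $H=H_0\ast\langle h\rangle$. Let $G'$ be the quotient of $G(Q,H)$ by the finitely many central elements $r_1$ with $r$ a defining relator of $\Gamma$. It is finitely presented. The image $Z'$ of $Z$ is generated by the $z_{i,p}=[b,c_{i,p}]_1$, and $G'/Z'=\bar G$.

We have $Z'=\bigoplus_{i,p}\langle z_{i,p}\rangle$, with $z_{i,p}$ of order $p$. Indeed, $[b,c_{i,p}]^p\equiv[b,c_{i,p}^p]\equiv1$ modulo $[F,R]$. Conversely, form the HNN extension of $(\Gamma\ast\langle t\rangle)\times C^{ab}$ in which $b$ centralises $C^{ab}$ and multiplies each element of $C$ by its class in $C^{ab}$. The map from $F$ to this group restricts to an invariant homomorphism $R\to C^{ab}$. It kills the relators of $\Gamma$ and sends $[b,c_{i,p}]$ to the class of $c_{i,p}$, so Corollary \ref{cor:centre} gives the assertion.

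Every power of $z_{i,p}$ has length at most $8pd_{i,p}=8D_i/p^2$ in $G'$. On the other hand, by Lemma \ref{lem:tessellate} there is a constant $C_0$ such that every element of $Z'$ with non-zero $(i,p)$-coordinate has length at least $d_{i,p}/C_0$.

\emph{Step 2: the cones.} Let $\mathcal P$ be an infinite set of primes and let $\mathcal P_{i(j)}$ consist of its first $j$ elements. Let $\mathcal X$ and $\mathcal Y$ be the asymptotic cones of $G'$ and $\bar G$ for the scaling sequence $(D_{i(j)})_j$ and some non-principal ultrafilter. Let $A$ be the ultralimit of $Z'$ in $\mathcal X$. It is an abelian group which acts isometrically on $\mathcal X$, with $d(x,ax)=d(1,a)$ for all $x$. The projection $q\colon\mathcal X\to\mathcal Y$ identifies $\mathcal Y$ with the metric quotient $\mathcal X/A$.

For large $i$, elements of $Z'$ of length $O(D_i)$ have no coordinates with index $>i$. The subgroup spanned by the indices $<i$ has diameter $O(D_{i-1})=o(D_i)$. In index $i$, a non-zero $p$-coordinate forces length $\geq D_i/(C_0p^3)$, while the primes $>p$ span a subgroup of diameter $\leq8D_i/p$. Hence $A\cong\prod_{p\in\mathcal P}\ZZ/p$ as a compact group.

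Thus $\mathcal X$ is the inverse limit of the finite regular coverings $\mathcal X/A'\to\mathcal Y$, with $A'\leq A$ open. So paths lift uniquely, and each loop in $\mathcal Y$ has a monodromy in $A$. Projecting a geodesic from $x$ to $ax$ shows that, at any base point, every $a\in A$ is the monodromy of a loop of length at most $\operatorname{diam}A$.

\emph{Step 3: for each $y$, the space $\mathcal Y\setminus\{y\}$ has uncountably many components.} Since $Q\cap hQh^{-1}=1$, the intersection of $E_i$ with its conjugate by $h^{(i)}$ is $\langle X_i\rangle$. So the joint stabiliser of the vertices $h^{(1)}P_0$ and $h^{(2)}P_0$ of the Bass--Serre tree is $\langle X_1\rangle\cap\langle X_2\rangle=1$. The action is minimal and fixes no end, and $\bar G$ is not virtually cyclic. Hence $\bar G$ is acylindrically hyperbolic \cite[Theorem 2.1]{MO}. It therefore contains an undistorted free subgroup $F_2$ whose geodesics are Morse quasi-geodesics in $\bar G$ \cite{DGO,Si}.

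In any asymptotic cone, each point on the ultralimit of a Morse quasi-geodesic separates its two halves \cite[Proposition 3.24]{DMS}. Apply this, with varying base points, to a bi-infinite geodesic of $F_2$ whose label contains every reduced word. It follows that distinct directions at the base point of the cone of $F_2$ lie in distinct components of the complement of this point in $\mathcal Y$. There are uncountably many such directions, and $\mathcal Y$ is homogeneous.

\emph{Step 4: the fibres of $q$ are the minimal compact sets which disconnect $\mathcal X$.} Fibres disconnect $\mathcal X$ by Step 3. Let $\mathcal C\subset\mathcal X$ be compact and contain no fibre, and let $y\in\mathcal Y$. The components of $\mathcal Y\setminus\{y\}$ are open, so the separable set $q(\mathcal C)$ misses one of them, say $U$. Each point of $U$ lies on a bi-infinite geodesic, one half of which avoids $y$, so $U$ is unbounded. Travel along a geodesic from $y$ to a point of $U$ at distance $>\operatorname{diam}A$, traverse a loop from Step 2, and return. This realises any monodromy by a loop whose interior lies in $U$.

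Hence the non-empty set $q^{-1}(y)\setminus\mathcal C$ lies in a single path component of $\mathcal X\setminus\mathcal C$. Since $\mathcal C$ is closed and $q$ maps balls onto balls, this component is locally constant in $y$. So $\mathcal X\setminus\mathcal C$ is connected, as required.

By Step 4, a homeomorphism between the cones for $\mathcal P$ and $\mathcal P'$ maps fibres to fibres. It induces a homeomorphism of the quotients and an isomorphism of the monodromy groups. Comparing their torsion gives $\mathcal P=\mathcal P'$.
\end{proof}

\subsection{Coabelian subgroups}
We reduce to the quadratic case of \cite{KLI}. A reduction of this kind, to products of free groups, is used in \cite{ABILM}.

\begin{proof}[Proof of Theorem \ref{thm:coabelian}]
Finite presentability and the bound $f\preccurlyeq\delta_K$ are proved in \cite{KLI}. If $r=3$, put $A=\ZZ^m$ and $B=0$. The sections extend to epimorphisms $\widehat G_i=A\ast B\ast F(Y_i)\to G_i$ for suitable finite sets $Y_i\subset\ker\phi_i$. Let $N_i$ be their kernels and let $\widehat K\leq\prod_i\widehat G_i$ be the preimage of $K$. Then $K=\widehat K/\prod_iN_i$. Since $\prod_i\widehat G_i$ has quadratic Dehn function, so does $\widehat K$ by \cite[Theorems 3.2 and 4.2]{KLI}.

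For each $i$ fix distinct indices $j,j'\neq i$. For $g\in\widehat G_i$ with image $a+b\in A\oplus B$, let $\iota_i(g)$ have entries $g$, $-a\in A\leq\widehat G_j$ and $-b\in B\leq\widehat G_{j'}$ in the coordinates $i,j,j'$, and trivial entries otherwise. Then $\iota_i\colon\widehat G_i\to\widehat K$ is a homomorphism. It restricts to the standard inclusion on $N_i$, and so descends to a homomorphism $G_i\to K$.

Generate $K$ by the images of finitely many generators of $\widehat K$. A null-homotopic word $w$ of length $n$ in $K$ represents an element $(w_1,\dots,w_r)\in\prod_iN_i$, where the $w_i$ are words of length $O(n)$. Thus $w=\prod_i\iota_i(w_i)$ in $\widehat K$, at cost $O(n^2)$. Each $w_i$ is null-homotopic in $G_i$, so $\iota_i(w_i)$ has area $O(\delta_{G_i}(O(n)))$ in $K$. As $n^2\preccurlyeq f$ and $\delta_{G_i}\preccurlyeq f$, we obtain $\delta_K\preccurlyeq f$.
\end{proof}

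\end{document}
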